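\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sp}{\mathbb{S}^1}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\,\mathrm{d}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\sign}{sign}
\numberwithin{equation}{section}

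\begin{document}

\title[Homogenization of weighted curvature flow]{Homogenization of weighted curvature flow\\ in arbitrary periodic planar media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a planar interface driven by the weighted curvature of a periodic surface tension, as the period tends to zero. The kinetic relation between speed and driving force may be linear up to an arbitrarily large speed, but must grow at least cubically at infinity. We prove that, for every smooth periodic medium, the level set solutions converge for all times to a unique anisotropic curvature flow. We assume no smallness, no laminar structure, and no regularity of plane-like minimizers. The effective law is an explicit Einstein relation on a measurable set of directions and vanishes in the other directions, and we establish a comparison principle for such laws. The purely linear kinetic relation is not covered; its Einstein relation is obtained as an iterated limit.
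\end{abstract}
\maketitle

\section{Introduction}
Phase boundaries in composites and patterned materials move through a landscape in which the surface tension varies on a very small scale. At equilibrium this landscape averages out to an anisotropic surface tension. The dynamics are much less clear. An interface may be trapped by microscopic energy barriers, it may slide over them, or it may advance in sudden jumps, and which of these happens depends erratically on its orientation. In this paper we show that in the plane these effects always add up to one macroscopic law of motion, provided that fast motion is sufficiently damped, and we compute this law.

Let $\sigma$ and $m$ be smooth, positive, $\Z^2$-periodic functions, and write $\sigma_\eps=\sigma(\cdot/\eps)$ and $m_\eps=m(\cdot/\eps)$. The energy of a phase $A\subset\R^2$ is the weighted perimeter $\int_{\partial A}\sigma_\eps\de\mathcal H^1$. We consider its gradient flow
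\begin{equation}\label{eq:flow}
m_\eps\, f(V)=\sigma_\eps H-\nabla\sigma_\eps\cdot n\qquad\text{along }\partial A(t),
\end{equation}
where $n$ is the inner normal, $V$ is the velocity in the direction $n$, and $H=-\nabla\cdot n$ is the curvature. The odd increasing function $f$ is the \emph{kinetic relation}. For $m=\sigma$ and $f(V)=V$, this is the weighted mean curvature flow that Ganedi, Marveggio, and Stinson \cite{GMS} derive from an Allen--Cahn equation with moving wells. They name homogenization as a main motivation for such models and leave it aside. We treat kinetic relations such as
\begin{equation}\label{eq:fL}
f_L(V)=\max\{V,\,V^3/L^2\}\qquad\text{for }V\ge0,
\end{equation}
which agrees with the linear relation for all speeds below an arbitrary threshold $L$.

The energies converge to an anisotropic perimeter with density $\bar\sigma$. The natural guess for the dynamics is an \emph{Einstein relation} \cite{Spohn}: the driving force should be the first variation of the homogenized energy, and the friction should be that of a flat front. To compute this friction, suppose that the plane is foliated by minimal interfaces with mean normal $n$, given as the level sets of a function $\Theta_n=n\cdot y+\text{periodic}$. A front which runs through the leaves with mean speed $V$ has local speed $V/|\nabla\Theta_n|$. This suggests the law
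\begin{equation}\label{eq:effective}
\int_{\T^2}m\, f\Big(\frac{V}{|\nabla\Theta_n|}\Big)\de y=(\bar\sigma+\bar\sigma'')(n)\,H,
\end{equation}
with $V=0$ if there is no foliation or if the integral diverges. The difficulty is that none of the objects in \eqref{eq:effective} is regular. The function $\bar\sigma$ may have a corner at every rational direction \cite{CGN}. Foliations are invariant tori of a geodesic flow, and their directions may form a nowhere dense set of positive measure. Outside the perturbative regime, $\Theta_n$ is only known to be continuous and monotone. Thus there are no correctors on which to base an asymptotic expansion.

Our main result (Theorem \ref{thm:main}) is that \eqref{eq:flow} nevertheless converges to \eqref{eq:effective} for \emph{every} pair $\sigma,m$, for all bounded uniformly continuous initial level set functions, and for all times. The limit equation depends only measurably on the normal, and we prove that it is well posed (Theorem \ref{thm:comparison}). Letting $L\to\infty$ in \eqref{eq:fL} afterwards gives a linear Einstein relation (Corollary \ref{cor:linear}). We do not prove that the limits $\eps\to0$ and $L\to\infty$ commute, so the case $f(V)=V$ remains open; see Remark \ref{rem:linear}.

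The proof replaces correctors by exact solutions. To show that the interface is not faster than predicted, we study convex curves by means of minimizing measures. To show that it is not slower, we study convex solutions that translate periodically. Their tangent directions sweep across the invariant tori, and their dissipation equals the area swept in phase space. The danger is that they meet the tori mostly where the friction is atypically large. We exclude this by combining an ordering property of lattice translates with a regularity result: if the friction integral in \eqref{eq:effective} is finite and $\bar\sigma+\bar\sigma''>0$, then the slope field of the foliation has an integrable second derivative across the leaves (Lemma \ref{lem:regularity}). This is where cubic growth is used.

We now describe earlier work. For the Allen--Cahn equation in a periodic medium, Barles and Souganidis \cite{BS} obtained an anisotropic curvature flow under the hypothesis that a smooth family of pulsating standing waves exists. Morfe \cite{Morfe} showed that this hypothesis can fail, and proved convergence and the Einstein relation for graphs in laminar media. A sharp interface model in laminar media was treated by Barles, Cesaroni, and Novaga \cite{BCN}, and the case of an oscillating mobility alone by Morfe \cite{MorfeMobility}. Feldman and Morfe \cite{FM} formulate the expected Einstein relation for \eqref{eq:flow} with linear $f$, and construct planar media in which every direction is pinned. Recently, Cristoferi, Ganedi, and Pignatelli \cite{CGP} treated heterogeneities much finer than the diffuse interface, for which the limit is isotropic. Fronts driven by a bulk force lead to a different scaling and a first order limit; see \cite{LS,CM,FI}. To our knowledge, Theorem \ref{thm:main} is the first homogenization result for a curvature flow with oscillating surface tension that makes no structural assumption on the medium.

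Several of our tools have older relatives. The two estimates in Lemma \ref{lem:regularity} are in the spirit of Kotani theory \cite{Kotani} and of Herman's use of the Schwarzian derivative for invariant curves \cite{Herman}. Convergence of perimeters through outward minimality appears in \cite{DPL}, time-periodic sliding solutions in \cite{BM,DY}, and comparison principles for equations that are discontinuous in the gradient in \cite{GSS,MS}.

\subsection*{Overview}
Section \ref{sec:setting} contains the assumptions and the definition of the effective law. In Section \ref{sec:main} we state the homogenization theorem and deduce it from two barrier constructions. These are carried out in Sections \ref{sec:slow} and \ref{sec:fast}. Section \ref{sec:comparison} treats uniqueness and stability for the effective flow, and Appendix \ref{sec:appendix} constructs the translating solutions.

\section{Mathematical setting}\label{sec:setting}

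\subsection{Notation}
We write $\T^2=\R^2/\Z^2$, and $n^\perp$ for the rotation of $n$ by a right angle. A direction is rational if it is parallel to an integer vector. For a $BV$ function $T$, we denote by $DT$ its derivative and by $\nabla T$ the density of the absolutely continuous part. For a bounded even function $\varrho\ge0$ on $\Sp$, the \emph{convex set with radius of curvature $\varrho$} is the compact convex set, unique up to translation, whose support function solves $h+h''=\varrho$. Constants $C$ do not depend on $\eps$.

\subsection{Setting}
Throughout, $\sigma,m\in C^\infty(\T^2;(0,\infty))$. The function $f$ is odd, convex on $[0,\infty)$, and satisfies, for some $\alpha\ge3$,
\begin{equation}\label{eq:growth}
C^{-1}(V+V^\alpha)\le f(V)\le C(V+V^\alpha)\qquad\text{for }V\ge0.
\end{equation}
The superlevel sets of a function $u_\eps$ evolve by \eqref{eq:flow} if
\begin{equation}\label{eq:levelset}
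\partial_tu_\eps=|\nabla u_\eps|\,f^{-1}\Big(\frac1{m_\eps}\nabla\cdot\Big(\sigma_\eps\frac{\nabla u_\eps}{|\nabla u_\eps|}\Big)\Big)\qquad\text{in }\R^2\times(0,\infty).
\end{equation}
Since $f^{-1}$ is Lipschitz, this equation has a comparison principle and a unique viscosity solution for each initial datum in $BUC(\R^2)$; see \cite{GGIS,Giga}.

\begin{remark}[Smoothing the kinetic relation]\label{rem:smooth}
We can approximate $f$ locally uniformly by smooth odd functions which are convex on $[0,\infty)$, affine for large $V$, and lie between $V/C$ and $C(V+V^\alpha)$ for $V\geq 0$. For fixed $\eps$, the corresponding solutions of \eqref{eq:levelset} converge locally uniformly to $u_\eps$. By a diagonal argument, it is enough to study the limit $\eps\to0$ with $f$ replaced by such approximations $f_\eps\to f$. We do so in all proofs and in Propositions \ref{prop:slow} and \ref{prop:fast}. Then \eqref{eq:flow} is smooth and uniformly parabolic for each $\eps$.
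\end{remark}

\subsection{Minimal geodesics}
Weighted length is length for the metric $\sigma^2|\mathrm dy|^2$. The homogenized surface tension $\bar\sigma(\xi)$ is the stable norm of $\xi^\perp$. A \emph{minimal line with normal $n$} is a complete minimizing geodesic in $\R^2$ at bounded distance from $\R n^\perp$. We use the following classical facts \cite{Hedlund,Bangert88,Burago,Mather,Bangert94,Bangert99}.
\begin{enumerate}
\item[(M1)] A minimizing geodesic from $y$ to $y'$ is within Hausdorff distance $C$ of the segment $[y,y']$, and its length differs from $\bar\sigma((y-y')^\perp)$ by at most $C$. Minimal lines exist for every normal.
\item[(M2)] If $n$ is irrational, the minimal lines with normal $n$ are pairwise disjoint and $\bar\sigma$ is differentiable at $n$. If $n$ is rational, $\bar\sigma$ is differentiable at $n$ if and only if the periodic minimal lines with normal $n$ foliate the plane.
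\item[(M3)] Let $\mu\neq0$ be a finite measure on $\T^2\times\Sp$ which is \emph{closed}, meaning that $\int\nu^\perp\cdot\nabla\chi(y)\de\mu(y,\nu)=0$ for all $\chi\in C^1(\T^2)$. Put $\xi=\int\nu\de\mu$. Then $\int\sigma\de\mu\ge\bar\sigma(\xi)$. In case of equality, $\mu$ is carried by the unit normals of minimal lines with normal $\xi/|\xi|$. These lines are periodic if this direction is rational, and $\mu$ is determined by $\xi$ if it is irrational.
\end{enumerate}
We call $n$ \emph{foliated} if it is irrational and the minimal lines with normal $n$ cover the plane. Their unit normal field $\nu_n$ is then Lipschitz, and it is a calibration:
\begin{equation}\label{eq:calibration}
\nabla\cdot(\sigma\nu_n)=0,\qquad\int_{\T^2}\sigma\nu_n\de y=\nabla\bar\sigma(n).
\end{equation}
The same is true for a foliation by periodic minimal lines. For foliated $n$, the foliation is uniquely ergodic. Its transverse measure is given by a continuous function $\Theta_n\in BV_{\rm loc}$ such that $\Theta_n-n\cdot y$ is periodic and $D\Theta_n=\nu_n|D\Theta_n|$. The minimizing measure in (M3) for $\xi=n$ is $|D\Theta_n|$, lifted to the graph of $\nu_n$. By uniqueness, $\nu_n$ (uniformly) and $D\Theta_n$ (weakly) depend continuously on the foliated direction $n$.

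\subsection{The effective law}
Let $S=\bar\sigma+\bar\sigma''$, a nonnegative measure on $\Sp$. Let $s(n)$ be its derivative with respect to arc length where this exists and is finite, and $s(n)=0$ elsewhere. For foliated $n$ and $V>0$ we set
\begin{equation}\label{eq:fbar}
\bar f(n,V):=\int_{\T^2}m\,f\Big(\frac V{|\nabla\Theta_n|}\Big)\de y,\qquad M(n):=\int_{\T^2}\frac m{|\nabla\Theta_n|}\de y,
\end{equation}
with values in $(0,\infty]$. For other directions we set $\bar f=M=\infty$. The \emph{mobile directions} form the Borel set
\[
\cG:=\Big\{n\text{ foliated}:\ s(n)>0,\ \int_{\T^2}|\nabla\Theta_n|^{-\alpha}\de y<\infty\Big\}.
\]
For $n\in\cG$ we extend $\bar f(n,\cdot)$ to an odd homeomorphism of $\R$. The effective velocity $\cV$ is defined by
\begin{equation}\label{eq:law}
\bar f\big(n,\cV(n,H)\big)=s(n)H\quad\text{if }n\in\cG,\qquad \cV(n,H)=0\quad\text{if }n\notin\cG .
\end{equation}
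The next bound has an analogue for laminar media in \cite{Morfe}.

\begin{lemma}[Friction controls stiffness]\label{lem:stiffness}
The singular part of $S$ does not charge $\{M<\infty\}$. There is a constant $\Lambda$, depending only on $\sigma$, $m$, and $\inf_{V>0}f(V)/V$, such that $s(n)/\bar f(n,V)\le\Lambda/V$. In particular, $|\cV(n,H)|\le\Lambda|H|$.
\end{lemma}

\begin{proof}
Let $M(n)<\infty$. By (M3), $\bar\sigma(n\pm tn^\perp)\le\int_{\T^2}\sigma\,|D\Theta_n\pm tn^\perp|$, with equality for $t=0$. Applying $|a+b|\le|a|+b\cdot a/|a|+|b|^2/(2|a|)$ to the absolutely continuous parts gives
\[
\bar\sigma(n+tn^\perp)+\bar\sigma(n-tn^\perp)-2\bar\sigma(n)\le t^2\int_{\T^2}\frac\sigma{|\nabla\Theta_n|}\de y\le Ct^2M(n).
\]
Hence $s(n)\le CM(n)$, and $S$ does not have infinite symmetric derivative at $n$. It remains to note that $\bar f(n,V)\ge VM(n)/C$.
\end{proof}

\section{Homogenization and Einstein relation}\label{sec:main}

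We first say what it means to solve an equation whose coefficients are defined only for almost every normal. A \emph{law} is a function $\cV(n,H)$ that is measurable and even in $n$, continuous, nondecreasing, and odd in $H$, and satisfies $|\cV|\le\Lambda|H|$. For a smooth function $\varphi$ with $\nabla\varphi\ne0$ we write
\[
n_\varphi=\frac{\nabla\varphi}{|\nabla\varphi|},\qquad H_\varphi=-\nabla\cdot n_\varphi,\qquad V_\varphi=-\frac{\partial_t\varphi}{|\nabla\varphi|}.
\]

\begin{definition}[Solutions of the effective flow]\label{def:solution}
A bounded lower semicontinuous function $u$ on $\R^2\times[0,\infty)$ is a supersolution of $V=\cV(n,H)$ if there is a null set $\cN\subset\Sp$ such that the following hold at every local minimum of $u-\varphi$ with $\varphi$ smooth and $t>0$.
\begin{enumerate}
\item (Speed limit). If $\nabla\varphi\ne0$, then $V_\varphi\le\Lambda(H_\varphi)_+$.
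\item (Motion law). If $\nabla\varphi\neq0$ and $n_\varphi\notin\cN$, then $V_\varphi\le\cV(n_\varphi,H_\varphi)$.
\item (Critical points). If $\nabla\varphi=0$ and $\nabla^2\varphi=0$, then $\partial_t\varphi\ge0$.
\end{enumerate}
We call $u$ a subsolution if $-u$ is a supersolution, and a solution if it is both.
\end{definition}

For continuous $\cV$ and $\cN=\emptyset$, this is the usual notion of viscosity solution \cite{BG,Giga}.

\begin{theorem}[Homogenization in every periodic medium]\label{thm:main}
Let $\sigma,m\in C^\infty(\T^2;(0,\infty))$. Let $f$ be odd, convex on $[0,\infty)$, and satisfy \eqref{eq:growth} with $\alpha\ge3$. For $u_0\in BUC(\R^2)$, let $u_\eps$ solve \eqref{eq:levelset} with $u_\eps(\cdot,0)=u_0$. Then, as $\eps\to0$, the functions $u_\eps$ converge locally uniformly in $\R^2\times[0,\infty)$ to the unique solution of $V=\cV(n,H)$ with initial datum $u_0$, where $\cV$ is given by \eqref{eq:law}.
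\end{theorem}

\begin{corollary}[Linear Einstein relation]\label{cor:linear}
Let $u_{\eps,L}$ be the solution of \eqref{eq:levelset} for the kinetic relation $f_L$ in \eqref{eq:fL}, and define $\cG$ with $\alpha=3$. Then $\lim_{L\to\infty}\lim_{\eps\to0}u_{\eps,L}$ exists locally uniformly. It is the unique solution with initial datum $u_0$ of
\[
V=\mathbf 1_{\cG}(n)\,\frac{(\bar\sigma+\bar\sigma'')(n)}{M(n)}\,H .
\]
\end{corollary}

\begin{remark}[Moving and frozen media]
The limit is stationary for all initial data if and only if $\cG$ is a null set. If $\sigma$ is close to a constant in $C^k$ for large $k$, then most directions carry smooth foliations \cite{Moser}, and almost all of these belong to $\cG$ by \cite[Main Theorem, (i)]{KS}. At the other extreme, a contractible closed geodesic excludes all foliations, so that $\cG=\emptyset$. The corners of $\bar\sigma$, and the rest of the singular part of $S$, never contribute to the motion.
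\end{remark}

\begin{remark}[The linear kinetic relation]\label{rem:linear}
The restriction $\alpha\ge3$ is used only in Lemma \ref{lem:regularity}(ii). For $f(V)=V$, our proof would need to know that $|\nabla\Theta_n|^{-1}\in L^1(\T^2)$ implies $|\nabla\Theta_n|^{-1}\in L^3(\T^2)$ for almost every foliated $n$ with $s(n)>0$. We have not been able to prove or disprove this.
\end{remark}

\subsection{Intermediate results: Two families of barriers}
For $V_0>0$ and $a\ge1$ we set
\begin{equation}\label{eq:omega}
k(V):=1+a-\frac{aV_0}V,\qquad\omega(n):=\sup_{V>0}\frac{k(V)\,s(n)}{\bar f(n,V)}.
\end{equation}
Since $k(V)>0$ only for $V>V_0/2$, Lemma \ref{lem:stiffness} shows that $\omega$ is bounded and depends continuously on $(a,V_0)$, uniformly in $n$.

\begin{proposition}[Slow barriers]\label{prop:slow}
Let $Z$ be a compact convex set with interior. There are smooth solutions $A_\eps(t)$ of \eqref{eq:flow}, decreasing in $t$, with $A_\eps(0)\to Z$ in the Hausdorff distance and with the following properties.
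\begin{enumerate}
\item[(i)] If $Z$ is a disc of radius $r$, then for small $\eps$ the set $A_\eps(r^2/C)$ contains the concentric disc of radius $r/2$.
\item[(ii)] Suppose that $Z$ has a bounded even radius of curvature $\varrho\ge\omega+\kappa$, where $\kappa>0$. Then there is $t_0>0$ such that, for each $t<t_0$, every compact subset of $\{x\in Z:\dist(x,\partial Z)>V_0t\}$ lies in $A_\eps(t)$ for small $\eps$.
\end{enumerate}
\end{proposition}

\begin{proposition}[Fast barriers]\label{prop:fast}
For almost every $n\in\cG$ the following holds. Let $0<V<\cV(n,H)$. Every sequence $\eps\to0$ has a subsequence along which there are smooth solutions $A_\eps(t)$ of \eqref{eq:flow} in a fixed neighborhood of the origin in space-time that converge, together with their boundaries, to a translating set $A+t\mathbf v$. Here $\mathbf v\cdot n=V$, $0\in\partial A$, and near the origin
\[
A\supset\big\{x:\ x\cdot n>\tfrac12H(x\cdot n^\perp)^2\big\}.
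\]
\end{proposition}

Because \eqref{eq:flow} is invariant under $\eps\Z^2$, the limits of these barriers can be translated arbitrarily.

\subsection{Proof of Theorem \ref{thm:main} (Homogenization in every periodic medium)}

\begin{proof}
Let $u$ be the lower half-relaxed limit of $u_\eps$. We show that $u$ is a supersolution with $u(\cdot,0)\ge u_0$. Since $-u_\eps$ also solves \eqref{eq:levelset}, the upper half-relaxed limit is then a subsolution, and Theorem \ref{thm:comparison}(i) finishes the proof. We choose a symmetric null set $\cN$ such that every $n\notin\cN$ is a Lebesgue point of all the functions \eqref{eq:omega}, and such that Proposition \ref{prop:fast} holds on $\cG\setminus\cN$.

\textit{Step 1 (Initial datum and critical points).}
By Proposition \ref{prop:slow}(i) and comparison, if $u(\cdot,t)>\lambda$ on $\overline B_r(x)$, then $u(x,t')\ge\lambda$ for $t<t'<t+r^2/C$. The same barrier gives $u(\cdot,0)\ge u_0$. Suppose that item (3) of Definition \ref{def:solution} fails at $(x,t)$. Then there is $b>0$ such that, for any $K$ and all small $\tau$, we have $u(\cdot,t-\tau)>u(x,t)+b\tau$ on $\overline B_{K\sqrt\tau}(x)$. For large $K$ this is a contradiction.

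\textit{Step 2 (Use of barriers).}
Let $u-\varphi$ have a local minimum at a point where $\nabla\varphi\neq0$. We take this point as the origin of space-time and normalize $u(0,0)=\varphi(0,0)=0$. We pass to a sequence $\eps\to0$ that realizes the lower limit at the origin.

Suppose that $B_\eps(t)$ are smooth solutions in a small cylinder around the origin with two properties. First, on the parabolic boundary they lie in a fixed compact subset of $\{\varphi>0\}$. Second, after a translation that can be taken arbitrarily small, they contain a fixed space-time neighborhood of the origin for small $\eps$. Then $u_\eps\ge\gamma>0$ on the translated sets along the parabolic boundary. By comparison the same holds inside the cylinder, so that $u(0,0)\ge\gamma$. Hence such solutions cannot exist.

\textit{Step 3 (The case $V_\varphi>0$).}
Write $n=n_\varphi$ and $H=(H_\varphi)_+$. If item (1) fails, choose $\Lambda H<V_0<V_\varphi$ and $a=1$. Then $k(V)\le V/V_0$ and $\omega\le\Lambda/V_0$. Thus Proposition \ref{prop:slow}(ii) applies to a disc $Z$ of curvature larger than $H$.

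If item (2) fails, choose $\cV(n,H)<V_0<V_\varphi$. For $n\notin\cG$ we have $\omega(n)=0$. For $n\in\cG$, the function $\bar f(n,V)$ is convex both in $V$ and in $1/V$. Taking a supporting line in the variable $1/V$, we find $a\ge1$ with $\bar f(n,V)\ge k(V)\bar f(n,V_0)$ for all $V>0$. Then $\omega(n)=s(n)/\bar f(n,V_0)$. In both cases $\omega(n)H<1$. Let $Z$ have radius of curvature $\omega+\kappa$ with $\kappa$ small. Since $n$ is a Lebesgue point of $\omega$, the curve $\partial Z$ has a second order expansion, with curvature larger than $H$, at its point with inner normal $n$.

In either situation, place the point of $\partial Z$ with inner normal $n$ at $-V_0\tau n$. Choose $r$ small and then $\tau\ll r^2$. By Taylor expansion, $\varphi(\cdot,-\tau)>0$ on $Z\cap\overline B_r$, and $\varphi(\cdot,t)>0$ on $Z\cap\partial B_r$ for $|t|\le\tau$. The solutions $B_\eps(t)=A_\eps(t+\tau)$ contradict Step 2.

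\textit{Step 4 (The case $V_\varphi\le0$).}
Here only item (2) can fail, and then $n_\varphi\in\cG\setminus\cN$ and $H_\varphi<0$. Put $n=-n_\varphi$, and choose $H<|H_\varphi|$ and $V$ with $|V_\varphi|<V<\cV(n,H)$. Take $A_\eps(t)$, $A$, and $\mathbf v$ from Proposition \ref{prop:fast}. Near the origin and for $t\le0$, Taylor expansion gives $\varphi(\cdot,t)>0$ on the closure of the complement of $A+t\mathbf v$, except at $(0,0)$. The complements of $A_\eps(t)$ solve \eqref{eq:flow}, and they contradict Step 2 in a cylinder that ends slightly after time $0$.
\end{proof}

\subsection{Proof of Corollary \ref{cor:linear} (Linear Einstein relation)}

\begin{proof}
Neither $\cG$ nor $\Lambda$ depends on $L$. For $n\in\cG$, dominated convergence gives $\bar f_L(n,V)\to M(n)V$. The claim follows from Theorems \ref{thm:main} and \ref{thm:comparison}(ii).
\end{proof}

\section{Upper bound on the speed}\label{sec:slow}

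We let a geodesic polygon evolve and pass to the limit in its arrival time. On the microscopic scale the curves become minimal lines. They can sweep out area only in foliated directions, and in doing so they pay the friction $\bar f$.

\subsection{Proof of Proposition \ref{prop:slow} (Slow barriers)}

\begin{proof}
All geodesics in Steps 1 and 2 refer to the metric $\sigma_\eps^2|\mathrm dx|^2$, and $P_\eps$ denotes the weighted perimeter. The right-hand side of \eqref{eq:flow} is a positive multiple of the geodesic curvature.

\textit{Step 1 (Convex solutions).}
By (M1), we can approximate $Z$ by intersections of finitely many half-planes bounded by minimal lines, with $P_\eps\le C\mathcal H^1(\partial Z)$. We obtain $A_\eps(0)$ by rounding the corners with arcs of nonnegative geodesic curvature, inside tiny geodesically convex balls. Then $A_\eps(0)$ contains every minimizing geodesic between two of its points.

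The law \eqref{eq:flow} is uniformly parabolic, affine for large curvature, and invariant under reversal of the orientation. For such laws an embedded closed curve stays smooth and embedded, either forever or until it shrinks to a point \cite{Angenent1,Angenent2,Oaks}. By the maximum principle, $V>0$ for $t>0$. A geodesic therefore cannot touch $\partial A_\eps(t)$ from the inside, so $A_\eps(t)$ also contains all minimizing geodesics between its points.

Let $T_\eps$ be the arrival time, $n_\eps=\nabla T_\eps/|\nabla T_\eps|$, and $z_\eps=\sigma_\eps n_\eps$. In the swept region,
\begin{equation}\label{eq:arrival}
-\nabla\cdot z_\eps=m_\eps f_\eps(1/|\nabla T_\eps|)>0,
\end{equation}
and the integral of this function is at most $P_\eps(A_\eps(0))$. By the Cauchy--Schwarz inequality and the coarea formula,
\begin{equation}\label{eq:area}
|A_\eps(t)\setminus A_\eps(t')|\le\Big(\int|\nabla T_\eps|\Big)^{1/2}\Big(\int|\nabla T_\eps|^{-1}\Big)^{1/2}\le C\mathcal H^1(\partial Z)\sqrt{t'-t},
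\end{equation}
where the integrals are over $A_\eps(t)\setminus A_\eps(t')$.

\textit{Step 2 (Compactness and convergence of perimeters).}
It suffices to argue along a subsequence for which $A_\eps(t)$ has a Hausdorff limit $K_t$ for all small $t$. By (M1), $K_t$ is convex. Since $A_\eps(t)$ is simply connected, it contains the geodesic triangles spanned by its points. Hence it contains any compact subset of $\operatorname{int}K_t$ for small $\eps$. By \eqref{eq:area}, $K_t$ is a convex subset of $Z$ of almost full area, and (i) follows.

Now assume the hypothesis of (ii), and let $d=\dist(\cdot,\R^2\setminus Z)$. By \eqref{eq:area} there is $t_1>0$, independent of the subsequence, with $K_{t_1}\supset\{d\ge\kappa/2\}$. We set $T_\eps=0$ outside $A_\eps(0)$ and $T_\eps=t_1$ in $A_\eps(t_1)$. Then $T_\eps\to T$ in $L^1$, where $T$ is the quasiconcave $BV$ function with superlevel sets $K_t$. Such a function is differentiable almost everywhere \cite{Crouzeix}. Put $D=\operatorname{int}Z\setminus K_{t_1}$.

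Let $F$ be a convex polygon containing $K_t$ in its interior, and let $F_\eps\supset A_\eps(t)$ be a geodesic polygon approximating it. Integrating \eqref{eq:arrival} over $(F_\eps\cap A_\eps(0))\setminus A_\eps(t)$ gives $P_\eps(A_\eps(t))\le P_\eps(F_\eps\cap A_\eps(0))$. Cutting along a minimal line does not increase $P_\eps$, so this is at most $P_\eps(F_\eps)+o(1)$. We use (M1), let $F$ shrink to $K_t$, and integrate in $t$ to obtain
\begin{equation}\label{eq:energyconv}
\limsup_{\eps\to0}\int\sigma_\eps|\nabla T_\eps|\de x\le\int\bar\sigma(DT).
\end{equation}

\textit{Step 3 (Two-scale limit of the dissipation).}
Push forward the measures $|\nabla T_\eps|\de x$ and $\mathrm dx$ on $\{0<T_\eps<t_1\}$ by $x\mapsto(x,x/\eps,n_\eps(x))$. Along a subsequence they converge to measures $\mu$ and $\lambda$ on $\R^2\times\T^2\times\Sp$. The projection of $\lambda$ to $D\times\T^2$ is Lebesgue measure. Testing the divergence free field $(\nabla T_\eps)^\perp$ with $\eps\chi(x/\eps)\phi(x)$ shows that the fibers of $\mu$ over $x$ are closed. Moreover, the projection of $\nu\mu$ to $\R^2$ is $DT$. By \eqref{eq:energyconv}, equality holds in (M3) on almost every fiber. Write $\mu_x\de x$ for the part of $\mu$ that is absolutely continuous in $x$, and $\lambda=\lambda_x\de x$. Then
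\[
\int\nu\de\mu_x=\nabla T(x),\qquad\int\sigma\de\mu_x=\bar\sigma(\nabla T(x))\qquad\text{for a.e.\ }x\in D.
\]

The functions $w\mapsto wf_\eps(w)$ are convex, bounded below by $w^2/C$, and converge locally uniformly. We apply the lower semicontinuity of convex functionals of pairs of measures \cite[Theorem 2.34]{AFP} to \eqref{eq:arrival}. It gives $\lambda=w\mu$ for a density $w$, and
\begin{equation}\label{eq:divz}
-\nabla\cdot z\ge e\de x\quad\text{in }D,\qquad z(x):=\int\sigma\nu\de\lambda_x,\quad e(x):=\int mf(w)\de\lambda_x>0.
\end{equation}
Since $\lambda_x\ll\mu_x$, we have $\nabla T(x)\ne0$ for almost every $x\in D$, and the minimal lines in the support of $\mu_x$ cover $\T^2$. Put $N=\nabla T/|\nabla T|$. By (M2), (M3), and \eqref{eq:calibration}, $\bar\sigma$ is differentiable at $N(x)$ and $z=\nabla\bar\sigma(N)$. If $N(x)$ is irrational, then it is foliated, and $\mu_x$ is the lift of $|\nabla T(x)|\,|D\Theta_N|$. Thus $w=1/(|\nabla T||\nabla\Theta_N|)$ holds $\lambda_x$-almost everywhere, and
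\begin{equation}\label{eq:e}
e(x)=\bar f\big(N(x),1/|\nabla T(x)|\big).
\end{equation}

\textit{Step 4 (A Crofton formula).}
At points of differentiability,
\[
\nabla\bar\sigma(N)=\frac12\int_{\Sp/\pm}\sign(N\cdot n^\perp)\,n^\perp\de S(n).
\]
Only countably many $n$ satisfy $|\{N=\pm n\}|>0$, and these are not atoms of $S$. For every other $n$, consider the straight lines $\{x\cdot n=\xi\}$. By quasiconcavity, on almost every such line $\sign(N\cdot n^\perp)$ has at most one jump in $D$, from $1$ to $-1$. Hence $-\nabla\cdot z$ is the image of the measure $S\otimes\mathrm d\xi$ on unoriented lines under the map that sends a line to its jump point. If $T$ is differentiable at a jump point with $\nabla T\neq0$, then this point maximizes $T$ on the line, and $N=\pm n$ there.

For a Borel set $B\subset D$, let $\mathcal L(B)$ be the set of lines on which $T$ attains its maximum at a point of $B$. By \eqref{eq:divz}, for every even Borel function $b\ge0$ on $\Sp$,
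\[
\int_Bb(N)\,e\de x\le\int_{\mathcal L(B)}b(n)\de S(n)\de\xi .
\]
Taking $b=\mathbf 1_{\{\pm n\}}$ shows that $N$ is irrational almost everywhere. Now take $b(n)=\sup_Vk(V)/\bar f(n,V)$. It vanishes where $M=\infty$, so $bS=\omega\mathcal H^1$ by Lemma \ref{lem:stiffness}. With \eqref{eq:e} we arrive at
\begin{equation}\label{eq:crofton}
\int_B\big(1+a-aV_0|\nabla T|\big)\de x\le\int_{\mathcal L(B)}\omega(n)\de\mathcal H^1(n)\de\xi .
\end{equation}

\textit{Step 5 (Comparison with parallel sets).}
Let $t_0=t_1/2$. Choose $\chi\in C^1$ with $\chi(r)=r/V_0$ for $r\le V_0t_0$, $0<\chi'\le1/V_0$, and $\chi<t_1$. Let $T_0=\chi(d)-\gamma$, where $\gamma>0$ is such that $\{T=T_0\}$ is a null set. Put $B=\{T<T_0\}$, so that $B\subset D\cap\{d<\kappa/2\}$. The perimeter of convex sets is monotone under inclusion. We apply this to $\{T>t\}\cap\{T_0>t\}\subset\{T_0>t\}$ and integrate in $t$, which gives
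\[
\int_B|\nabla T|\de x\le\int_B|\nabla T_0|\de x\le|B|/V_0 .
\]
So the left-hand side of \eqref{eq:crofton} is at least $|B|$.

Suppose that $T$ attains its maximum on a line at $x\in B$, and let $x'$ maximize $T_0$ on this line. Then $T(x')\le T(x)<T_0(x)\le T_0(x')$, so $x'\in B$. Thus each line of $\mathcal L(B)$ is tangent to a level curve of $d$ at a point of $B$. These level curves have radius of curvature $\varrho-d\ge\omega+\kappa/2$, and the area element in the coordinates $(n,\xi)$ of the tangent line is $(\varrho-d)\de\mathcal H^1(n)\de\xi$. The right-hand side of \eqref{eq:crofton} is therefore at most
\[
\frac{\|\omega\|_\infty}{\|\omega\|_\infty+\kappa/2}\,|B|.
\]
We conclude that $|B|=0$. Letting $\gamma\to0$ gives $K_t\supset\{d>V_0t\}$ for $t<t_0$, which proves (ii).
\end{proof}

\section{Lower bound on the speed}\label{sec:fast}

This section contains the core of the argument. We pass to coordinates in which the leaves are graphs, prove two lemmas on foliations, and then use them to compute the shape of a translating solution.

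\subsection{Graph coordinates}\label{subsec:graph}
Fix a foliated direction $n_*$. By \eqref{eq:calibration}, the form $\sigma\nu_{n_*}^\perp\cdot\mathrm dy$ is closed, and it does not vanish along the leaves. Approximating it by a smooth closed form with rational periods gives a fibration of $\T^2$ by circles transverse to the leaves. Hence there is a diffeomorphism $\Psi=\mathsf B+\text{periodic}$ of $\R^2$, with $\mathsf B\in SL_2(\Z)$, such that the leaves are graphs $y=y(x)$ in the new coordinates $(x,y)\in\R\times\R$, with $\nu_{n_*}$ pointing into the epigraphs. The same is then true for all foliated $n$ near $n_*$, with slopes bounded by some $v_1$. Countably many such charts cover $\cG$, and we work in one of them.

The weighted length of a graph is $\int L(x,y,y')\de x$, where $L$ is smooth and periodic in $(x,y)$, and $0<L_{vv}\le C$. Let $j=\det\nabla\Psi$. After dividing space and time by $\eps$, the epigraph of $U(\cdot,t)$ solves \eqref{eq:flow} if and only if
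\begin{equation}\label{eq:graph}
\mathsf k:=\partial_x\big(L_v(x,U,U_x)\big)-L_y(x,U,U_x)=\eps\,j\,m\,f_\eps\Big(\frac{j\sigma\,U_t}{L(x,U,U_x)}\Big).
\end{equation}
Given a mean speed $c>0$, we write the right-hand side as $\eps\ff_\eps(G)$ with $G=U_t/c$, suppressing the dependence on position and slope. We define $\ff$ in the same way from $f$. For bounded slopes, $G/C\le\ff_\eps(G)\le C(G+G^\alpha)$.

We label a direction by the mean slope $p$ of its leaves, and regard $\cG$ as a set of slopes. Let $\beta(p)=\bar\sigma((\mathsf B(1,p))^\perp)$. For $p\in\cG$ we use the following objects.
\begin{itemize}
\item The leaves solve $y'=\psi_p(x,y)$, and $P_p=L_v(x,y,\psi_p)$. Both are periodic and Lipschitz. Leaves with different mean slopes are never tangent, so $\psi_p<\psi_{p'}$ for $p<p'$.
\item The function $\theta_p=y-px+\text{periodic}$ is the multiple of $\Theta_n\circ\Psi$ that is constant on the leaves. We put $g_p=1/\partial_y\theta_p\in L^\alpha(\T^2)$, and $\av{\cdot}$ denotes the integral over $\T^2$ with respect to $\mathrm d\theta_p\de x$.
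\item By \eqref{eq:calibration}, there is a function $\phi_p=\beta'(p)(y-px)+\beta(p)x+\text{periodic}$ with $\partial_y\phi_p=P_p$ such that, along any graph,
\begin{equation}\label{eq:excess}
0\le L(x,y,y')-\tfrac{\mathrm d}{\mathrm dx}\phi_p(x,y(x))\le C\,|y'-\psi_p|^2 .
\end{equation}
\end{itemize}
A macroscopic graph $\bar U(x)+ct$ with slope $p$ has normal velocity $V=c/|\mathsf B(1,p)|$. A change of variables gives
\begin{equation}\label{eq:dictionary}
\beta''(p)\,\bar U''=s(n)H,\qquad F(p):=\int_{\T^2}\ff(g_p)\de x\de y=\bar f(n,V),
\end{equation}
where $\ff$ is evaluated at the slope $\psi_p$.

\subsection{Intermediate result: Regularity of mobile foliations}

\begin{lemma}[Regularity from finite friction]\label{lem:regularity}
Let $p\in\cG$. Then
\begin{enumerate}
\item[(i)] $\av{g_p^{-2}}\le C/\beta''(p)$, and $\theta_p(x,\cdot)$ is an absolutely continuous homeomorphism;
\item[(ii)] $\partial_y^2\psi_p$ and $\partial_y^2P_p$ belong to $L^1(\T^2)$.
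\end{enumerate}
\end{lemma}

\begin{proof}
We drop the index $p$. Since $\partial_y\theta>0$ almost everywhere, the inverse $h(x,\cdot)$ of $\theta(x,\cdot)$ is absolutely continuous, with $\partial_\theta h=g$. We have $h(x+1,\theta)=h(x,\theta+p)$. Because $\alpha\ge3$,
\begin{equation}\label{eq:L4}
\av{g^4}=\int_{\T^2}g^3\de x\de y<\infty .
\end{equation}

\textit{Step 1 (Proof of (i)).}
Let $\zeta$ be a trigonometric polynomial in $(x,\theta+px)$ with mean $1$. As $p$ is irrational, $\zeta=1+\partial_x\chi$ for another such polynomial $\chi(x,\theta)$. Consider the curves $y=h(x,\theta(x))$ with $\theta(x)=\theta_0+tx+t\chi(x,\theta_0+tx)$. They have mean slope $p+t$ and satisfy $y'-\psi=tg\,(\zeta+O(t))$. Averaging \eqref{eq:excess} over $x$ and $\theta_0$ yields
\[
\beta(p+t)-\beta(p)-t\beta'(p)\le Ct^2\big(\av{g^2\zeta^2}+O(t)\big).
\]
Thus $\beta''(p)\le C\av{g^2\zeta^2}$. By density this holds for every bounded $\zeta$ with mean $1$. We take $\zeta$ proportional to $(g^2+\kappa)^{-1}$ and let $\kappa\to0$ to obtain the bound. In particular $\partial_\theta h>0$ almost everywhere, so $\theta(x,\cdot)$ is absolutely continuous.

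\textit{Step 2 (A two-point inequality).}
Write the geodesic equation as $y''=\Gamma(x,y,y')$. For $0<r<1$, consider the leaves $y_0=h(\cdot,\theta)$ and $y_1=h(\cdot,\theta+r)$, and let $\Delta=y_1-y_0$. For almost every $\theta$, the bounded functions $w_i=\partial_y\psi(x,y_i(x))$ solve the Riccati equation
\[
w_i'=-w_i^2+\Gamma^i_y+\Gamma^i_vw_i,
\]
where the index $i$ indicates evaluation along $y_i$. The bounded function $\bar w=\Delta'/\Delta$ solves $\bar w'=-\bar w^2+(\Gamma^1-\Gamma^0)/\Delta$. The trapezoidal rule on the segment from $(y_0,y_0')$ to $(y_1,y_1')$ gives
\[
2(\Gamma^1-\Gamma^0)/\Delta=\sum_{i=0,1}\big(\Gamma^i_y+\Gamma^i_v\bar w\big)+O(\Delta^2).
\]
Put $e_i=w_i-\bar w$ and $\mathsf N=\Delta^2(e_0+e_1)$. Since $w_i^2-\bar w^2=e_i^2+2\bar we_i$, we find
\[
\mathsf N'=\Delta^2\big(-e_0^2-e_1^2+\Gamma_v^0e_0+\Gamma_v^1e_1+O(\Delta^2)\big).
\]
Differentiating the Euler--Lagrange equation in $v$ shows that $(L^0_{vv})'=-\Gamma^0_vL^0_{vv}$. Also $\Gamma_v^1-\Gamma_v^0=O(\Delta)$. By Young's inequality,
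\[
(L^0_{vv}\mathsf N)'\le-C^{-1}\Delta^2(e_0^2+e_1^2)+C\Delta^4 .
\]
The left-hand side has mean zero. By Jensen's inequality we obtain
\begin{equation}\label{eq:twopoint}
\av{\Delta^2(w_1-w_0)^2}\le C\av{\Delta^4}\le Cr^4\av{g^4}.
\end{equation}

\textit{Step 3 (Proof of (ii)).}
Write
\[
\frac{|w_1-w_0|}r=\frac{\Delta\,|w_1-w_0|}{r^2}\cdot\frac r\Delta .
\]
The first factor is bounded in $L^2(\mathrm d\theta\de x)$ by \eqref{eq:L4} and \eqref{eq:twopoint}. The second is at most the average of $1/g$ over $[\theta,\theta+r]$, which converges in $L^2$ as $r\to0$ by (i). So the difference quotients in $\theta$ of $W(x,\theta)=\partial_y\psi(x,h(x,\theta))$ are uniformly integrable, and $\partial_\theta W\in L^1$. Composing with the monotone absolutely continuous map $\theta(x,\cdot)$ gives $\partial_y^2\psi\in L^1$. The claim for $P$ follows from the chain rule.
\end{proof}

\subsection{Intermediate result: Two neighboring foliations}
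Let $p<p'$ belong to $\cG$. Each leaf of one foliation meets each leaf of the other exactly once. Hence $(\theta_p,\theta_{p'})$ is a homeomorphism of $\R^2$. It turns $\Z^2$-translations into translations by the lattice
\[
\mathbb L(p,p')=\{(l-qp,\,l-qp'):(q,l)\in\Z^2\},
\]
which has covolume $p'-p$. We call $\rho$ \emph{admissible} if this lattice has a fundamental parallelogram of diameter less than $\rho$. Then every open square of side $\rho$ contains a lattice point. If all nonzero lattice vectors have length at least $\lambda_1$, a reduced basis shows that $C(p'-p)/\lambda_1$ is admissible. In particular, there are admissible numbers tending to $0$ when one slope tends to the other, fixed, irrational slope.

\begin{lemma}[The gap between two foliations]\label{lem:gap}
Let $\rho$ be admissible, $\delta=P_{p'}-P_p>0$, and $\eta=\beta'(p')-\beta'(p)$.
\begin{enumerate}
\item[(i)] $\osc_{\R^2}\big((p'-p)x-\theta_p+\theta_{p'}\big)\le2\rho$.
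\item[(ii)] On every vertical segment $I$, we have $\big|\int_I\delta\de y-\eta\int_I\mathrm d\theta_p\big|\le3\eta\rho$.
\item[(iii)] Let $3\rho\le r\le1/2$. Along any $C^1$ graph with $\psi_p\le y'\le\psi_{p'}$ over an interval of length $X$,
\[
\int\big(|\partial_y\delta|+\delta\big)\de x\le C\Big(X+\frac\rho{p'-p}\Big)\Big(\frac\eta r\av{g_p^{-2}}+r\|\partial_y^2\delta\|_{L^1(\T^2)}\Big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that a function $\Phi$ is monotone in each of the coordinates $\theta_p,\theta_{p'}$, and that $\Phi-a\theta_p-b\theta_{p'}$ is periodic. Then this periodic function has oscillation at most $(|a|+|b|)\rho$. Indeed, given two points, translate the first by a lattice vector into the square of side $\rho$ that has the second as a corner and lies in the quadrant where $\Phi$ is larger.

Taking $\Phi=(p'-p)x$ gives (i). By \eqref{eq:excess}, $\Phi=\phi_{p'}-\phi_p$ is nondecreasing in both coordinates. Its coefficients satisfy $a,b\ge0$ and $a+b=\eta$, and $\partial_y\Phi=\delta$. Together with (i), this gives (ii).

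For (iii), we may assume $X\le X_0:=\rho/(p'-p)$. Along the graph $\theta_p$ is nondecreasing and $\theta_{p'}$ is nonincreasing. By (i), $\theta_p$ varies by at most $3\rho$. So the graph lies in a tube $\{|\theta_p-\theta_0|\le r\}$ over the same interval. Let $I$ be a vertical section of this tube. Then $|I|\le1$, and $\int_I\delta\de y\le C\eta r$ by (ii). By Jensen's inequality, $|I|^{-2}\le(2r)^{-3}\int_Ig_p^{-2}\de\theta_p$. Interpolation on $I$ gives
\[
\sup_I\big(|\partial_y\delta|+\delta\big)\le\frac C{|I|^2}\int_I\delta\de y+C\int_I|\partial_y^2\delta|\de y\le\frac{C\eta}{r^2}\int_Ig_p^{-2}\de\theta_p+C\int_I|\partial_y^2\delta|\de y.
\]
It remains to integrate in $x$. If two points of the tube differ by an integer vector, the corresponding point $(a,b)$ of $\mathbb L(p,p')$ satisfies $|a|\le2r$ and $|a-b|\le\rho$. There are at most $Cr\rho/(p'-p)$ such lattice points. Hence the tube covers $\T^2$ at most $CrX_0$ times, and (iii) follows.
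\end{proof}

\subsection{Proof of Proposition \ref{prop:fast} (Fast barriers)}

\begin{proof}
By Lemma \ref{lem:regularity} and the theorems of Lusin and Egorov, almost all of $\cG$ is covered by countably many compact sets $\cK\subset\cG$ with the following properties. The function $\beta'$ is Lipschitz on $\cK$, and the maps
\[
p\mapsto\beta''(p)\in(0,\infty),\qquad p\mapsto g_p\in L^\alpha(\T^2),\qquad p\mapsto\partial_y^2P_p\in L^1(\T^2)
\]
are continuous on $\cK$. (These maps are Borel, since $\partial_y\theta_p$ and $P_p$ depend continuously on $p$ as distributions.) Let $\cK^*$ be the set of density points of $\cK$. We prove the proposition for every $p_0\in\cK^*$, with $c=|\mathsf B(1,p_0)|V$. Constants may now depend on the chart, on $\cK$, and on $c$.

We modify $L$ for $|v|>v_1$ so that it remains smooth with $L_{vv}>0$ and does not depend on $(x,y)$ for $|v|\ge v_0$, for some $v_0>v_1$. To do so, multiply $L$ by a cut-off in $v$ and add a sufficiently convex function of $v$ that vanishes on $[-v_1,v_1]$. The modification is made only on the left-hand side of \eqref{eq:graph}. Theorem \ref{thm:translator} provides $R\le C/\eps$ and a solution $U$ of the modified equation on $[0,R]\times\R$ with $U_t>0$ and $U(x,t+1/c)=U(x,t)+1$. Its graphs foliate $[0,R]\times\R$. Their slope field $v(x,y)$ is periodic in $y$ and satisfies
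\begin{equation}\label{eq:order}
v(0,\cdot)=-v_0,\qquad v(R,\cdot)=v_0,\qquad v(x+1,y)\ge v(x,y).
\end{equation}

\textit{Step 1 (Crossings are almost ordered).}
Since $\mathsf k>0$, along each graph $U(\cdot,t)$ the function $v-\psi_p$ has exactly one zero, where it changes from negative to positive. Let $[x_-(p),x_+(p)]$ be the range of this zero as $t$ varies. Both endpoints are nondecreasing in $p$. We claim that, for $p<p'$ in $\cK$ and admissible $\rho$,
\begin{equation}\label{eq:wiggle}
x_+(p)\le x_-(p')+\frac{4\rho}{p'-p}.
\end{equation}
Otherwise there are points $z_1$ and $z_2$ with $v\le\psi_p$ at $z_1$, $v\ge\psi_{p'}$ at $z_2$, and abscissas $x_1>x_2+4\rho/(p'-p)$. Choose $z_3\in z_1+\Z^2$ with
\[
0<\theta_p(z_3)-\theta_p(z_2)<\rho,\qquad0<\theta_{p'}(z_2)-\theta_{p'}(z_3)<\rho.
\]
Then $x_3>x_2$, and $x_3<x_1$ by Lemma \ref{lem:gap}(i). By \eqref{eq:order}, $v\le\psi_p$ at $z_3$. Hence $\theta_p\ge\theta_p(z_3)$ on the graph through $z_3$ to the left of $z_3$, and this graph passes above $z_2$. In the same way, $\theta_{p'}\ge\theta_{p'}(z_2)$ on the graph through $z_2$ to the right of $z_2$, and this graph passes above $z_3$. The two graphs cross, which contradicts $U_t>0$.

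\textit{Step 2 (Dissipation is area in phase space).}
Let $\mathsf H$ be the Hamiltonian of $L$ and $P=L_v(x,y,v)$. Then
\begin{equation}\label{eq:burgers}
\partial_xP+\partial_y\big(\mathsf H(x,y,P)\big)=\mathsf k,\qquad\partial_xP_p+\partial_y\big(\mathsf H(x,y,P_p)\big)=0.
\end{equation}
It follows that $\frac{\mathrm d}{\mathrm dx}\int_\T(P-P_p)_+\de y=\int_\T\mathsf k\,\mathbf 1_{\{P>P_p\}}\de y$. On $[0,R]\times\T$ we use the measure
\[
\mathrm d\mu=\eps c\de x\de t=\eps\,G^{-1}\de x\de y,
\]
and we put $\Omega(p,p')=\{\psi_p<v\le\psi_{p'}\}$. Since $\int_\T P_p\de y=\beta'(p)$, integration in $x$ gives
\begin{equation}\label{eq:dissipation}
\int_{\Omega(p,p')}G\,\ff_\eps(G)\de\mu=\beta'(p')-\beta'(p).
\end{equation}
At fixed $x$, the function $G$ has time average $1$. By Jensen's inequality, \eqref{eq:dissipation} implies $\eps(x_-(p')-x_+(p))\le C(p'-p)$. For $p\in\cK^*$, we combine this with \eqref{eq:wiggle} for points of $\cK$ on both sides of $p$, and find $\eps(x_+(p)-x_-(p))\to0$. So along a subsequence $\eps x_\pm(p)\to X(p)$ for all $p\in\cK^*$, where $X$ is nondecreasing and Lipschitz. Our goal is
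\begin{equation}\label{eq:goal}
\liminf_{\cK^*\ni p\to p_0}\frac{X(p)-X(p_0)}{p-p_0}\ge\frac{\beta''(p_0)}{F(p_0)}.
\end{equation}

Let $J$ be the interval with endpoints $p_0$ and $p\in\cK^*$, and let $\Omega$ be the region that corresponds to its endpoints. Put $\ell=|J|$ and $\tau=|X(p)-X(p_0)|\le C\ell$. Fix $\kappa,\gamma\in(0,1)$. In Steps 3--5, $\ell$ is small depending on $\kappa$ and $\gamma$, and $\eps$ is small depending on all three. The constants $C$ depend on none of them.

\textit{Step 3 (Strips of width $\eps^{2/3}$).}
Divide $J$ into intervals of length $\eps^{2/3}$, dropping the remainder. We keep an interval if the extreme points $p_i<p_i'$ of $\cK$ in it are at least $\eps^{2/3}/2$ apart and $\mathbb L(p_i,p_i')$ has no nonzero vector shorter than $\gamma\eps^{1/3}$.

The intervals that violate the first condition have total length at most $2|J\setminus\cK|$. If only the second is violated, then $[p_i,p_i']\subset\{p'':|l-qp''|<\gamma\eps^{1/3}\}$ for some integers $l$ and $1\le q\le4\gamma\eps^{-1/3}$. These sets meet $J$ in measure at most
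\[
\sum_q(q\ell+2)\,\frac{2\gamma\eps^{1/3}}q\le8\gamma^2\ell+o(1).
\]
Number the kept intervals in increasing order, and put $\eta_i=\int_{\cK\cap[p_i,p_i']}\beta''$. Since $p_0$ is a density point,
\begin{equation}\label{eq:sumeta}
\sum_i\eta_i\ge(\beta''(p_0)-C\gamma)\,\ell .
\end{equation}

For a kept interval, $\rho=C\eps^{1/3}/\gamma$ is admissible. So \eqref{eq:wiggle} gives $x_+(p_i)\le x_-(p_i')+Q$ with $Q=C\eps^{-1/3}/\gamma$. The region $\Omega_i=\Omega(p_i,p_i')$ lies over an interval of length $X_i=x_+(p_i')-x_-(p_i)$. We have
\[
x_+(p_i')\le x_+(p_{i+1})\le x_-(p_{i+1}')+Q\le x_-(p_{i+2})+Q.
\]
There are at most $\ell\eps^{-2/3}$ intervals. Summing, we obtain
\begin{equation}\label{eq:overlap}
\eps\sum_i(X_i+Q)\le2\tau+o(1)+C\ell\eps^{1/3}Q\le C\ell/\gamma .
\end{equation}

\textit{Step 4 (The force needed to cross a strip).}
Let $\delta=P_{p_i'}-P_{p_i}$. We first bound $\delta$ from below. By Lemma \ref{lem:gap}(ii), at each $p\in\cK^*$ the map $p\mapsto P_p$ has the derivative $\beta''(p)/g_p$ along $\cK$, in the weak sense of measures. This map is increasing, and the increment of a monotone function is at least the integral of its derivative. Hence $\delta\ge\int_{\cK\cap[p_i,p_i']}\beta''(p)\,g_p^{-1}\de p$ almost everywhere. By Jensen's inequality,
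\begin{equation}\label{eq:gi}
\frac{\eta_i}\delta\le\bar g_i:=\frac1{\eta_i}\int_{\cK\cap[p_i,p_i']}\beta''(p)\,g_p\de p .
\end{equation}

While a graph $U(\cdot,t)$ crosses $\Omega_i$, the quantity $\lambda=(P-P_{p_i})/\delta$ goes from $0$ to $1$. By \eqref{eq:burgers}, for almost every $t$ its derivative along the graph satisfies
\[
\delta\,\lambda'=\mathsf k-\partial_y\Big(\mathsf H\big((1-\lambda)P_{p_i}+\lambda P_{p_i'}\big)-(1-\lambda)\mathsf H(P_{p_i})-\lambda\mathsf H(P_{p_i'})\Big),
\]
where $\lambda$ is held fixed under $\partial_y$. The expression in the large parentheses is $\delta^2$ times a smooth function of $(x,y,P_{p_i},P_{p_i'},\lambda)$. Therefore
\[
\lambda'\le\frac{\mathsf k}\delta+C\big(|\partial_y\delta|+\delta\big).
\]
By uniform continuity on $\cK$, we have $\|\partial_y^2\delta\|_{L^1}\to0$ as $\eps\to0$, uniformly in $i$. We apply Lemma \ref{lem:gap}(iii) with $r\eps^{-1/3}\to\infty$ sufficiently slowly. It shows that the last term has integral $(X_i+Q)\,o(\eps^{1/3})$ over the crossing. We multiply by $\eta_i\le C\eps^{2/3}$, average over $t$, and use \eqref{eq:gi} to get
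\[
\eta_i\le\int_{\Omega_i}\bar g_i\,\ff_\eps(G)\de\mu+(X_i+Q)\,o(\eps).
\]
By \eqref{eq:overlap}, the sum of the error terms tends to zero.

Next we replace the $\bar g_i$ by one continuous function $g\ge0$ on $\T^2$. Approximating $g_{p_0}$ in $L^\alpha(\mathrm dx\de y)\cap L^{\alpha+1}(\mathrm d\theta_{p_0}\de x)$, we can ensure that $\|g-g_{p_0}\|_{L^\alpha}\le\gamma^2$ and
\begin{equation}\label{eq:choiceg}
\Big|\int_{\T^2}\ff(g)\de x\de y-F\Big|+\big|\av{g\,\ff(g)}-F\big|+\big|\av{g\,\ff((1+\kappa)g)}-F_\kappa\big|\le\gamma .
\end{equation}
Here $F=F(p_0)$ and $F_\kappa=\int_{\T^2}\ff((1+\kappa)g_{p_0})\de x\de y$, and $\ff$ and $\av\cdot$ refer to the foliation with slope $p_0$. For small $\ell$ we have $\|\bar g_i-g\|_{L^\alpha}\le2\gamma^2$. Also $\ff_\eps(G)/G\le C(1+\ff_\eps(G))^{1-1/\alpha}$. By H\"older's inequality, \eqref{eq:dissipation}, and \eqref{eq:overlap},
\begin{align*}
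\sum_i\int_{\Omega_i}|\bar g_i-g|\,\ff_\eps(G)\de\mu
&\le C\Big(\eps\sum_i(X_i+1)\gamma^{2\alpha}\Big)^{\frac1\alpha}\Big(\eps\int_\Omega\big(1+\ff_\eps(G)\big)\de x\de y\Big)^{1-\frac1\alpha}\\
&\le C\gamma\ell .
\end{align*}
Together with \eqref{eq:sumeta}, this proves
\begin{equation}\label{eq:force}
\int_\Omega g\,\ff_\eps(G)\de\mu\ge(\beta''(p_0)-C\gamma)\,\ell .
\end{equation}

\textit{Step 5 (Minty's monotonicity argument).}
Up to a set lying over intervals of length $o(1/\eps)$, the region $\Omega$ is a vertical slab of width $\tau/\eps$. For continuous $\chi$ on $\T^2$ we therefore have $\int_\Omega\chi G\de\mu\to\tau\int_{\T^2}\chi\de x\de y$. In $\Omega$, the slope $v$ is uniformly close to $\psi_{p_0}$ when $\ell$ is small. By unique ergodicity, averages of $\chi$ along long pieces of the graphs are then close to $\av\chi$, so that $|\int_\Omega\chi\de\mu-\tau\av\chi|\le\gamma\ell$. With \eqref{eq:choiceg}, we find that $\int_\Omega G\,\ff_\eps(g)\de\mu$ and $\int_\Omega g\,\ff_\eps(g)\de\mu$ both differ from $\tau F$ by at most $C\gamma\ell$. Using \eqref{eq:dissipation} and \eqref{eq:force}, we conclude that
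\[
\int_\Omega(G-g)\big(\ff_\eps(G)-\ff_\eps(g)\big)\de\mu\le C\gamma\ell .
\]
By distinguishing whether $G\le(1+\kappa)g$ or not, we see that
\[
g\,\ff_\eps(G)\le g\,\ff_\eps((1+\kappa)g)+\kappa^{-1}(G-g)\big(\ff_\eps(G)-\ff_\eps(g)\big).
\]
Integrating this and using \eqref{eq:force} once more gives $\beta''(p_0)\,\ell\le\tau F_\kappa+C\gamma\ell/\kappa$. We let $\ell\to0$, then $\gamma\to0$, and then $\kappa\to0$. This proves \eqref{eq:goal}.

\textit{Step 6 (Conclusion).}
Choose $p_-<p_0<p_+$ in $\cK^*$. By \eqref{eq:goal}, $X_0=X(p_0)$ lies in the open interval $(X(p_-),X(p_+))$. On compact subsets of this interval, the functions $\eps U(x/\eps,t/\eps)$ have slopes bounded by $v_1$ for small $\eps$. They therefore describe solutions of the original flow. After a shift in time and along a subsequence, they converge locally uniformly to $\bar U(x)+ct$. The monotonicity of $\theta_p$ along the graphs gives $\bar U'\le p$ to the left of $X(p)$ and $\bar U'\ge p$ to the right. Since $p_0$ is a density point of $\cK^*$, \eqref{eq:goal} yields
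\[
\bar U(x)\le\bar U(X_0)+p_0(x-X_0)+\Big(\frac{F(p_0)}{\beta''(p_0)}+o(1)\Big)\frac{(x-X_0)^2}2\qquad\text{as }x\to X_0 .
\]
By \eqref{eq:dictionary}, this parabola has curvature $\bar f(n,V)/s(n)<H$ in the original coordinates. After a translation, the epigraphs are the required solutions.
\end{proof}

\section{Uniqueness and stability for the effective flow}\label{sec:comparison}

By Lusin's theorem, a law is continuous outside a small open set of directions. We remove these directions by eroding the level sets with a convex set that is almost flat in exactly those directions. This set is small because there are few of them.

\begin{theorem}[Comparison and stability]\label{thm:comparison}
Let $\cV$ be a law and $u_0\in BUC(\R^2)$.
\begin{enumerate}
\item[(i)] If $u$ is a subsolution and $v$ is a supersolution with $u(\cdot,0)\le u_0\le v(\cdot,0)$, then $u\le v$.
\item[(ii)] Let $\cV_j$ be laws with a common constant $\Lambda$ such that $\cV_j(n,\cdot)\to\cV(n,\cdot)$ locally uniformly for almost every $n$. If $u_j$ are solutions for $\cV_j$ with initial datum $u_0$, then $u_j$ converges locally uniformly to the solution for $\cV$ with this datum.
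\end{enumerate}
\end{theorem}

\subsection{Intermediate result: Erosion by a convex set}

\begin{lemma}\label{lem:erosion}
Let $v$ be a supersolution with exceptional set $\cN$. Let $E\subset\Sp\setminus\cN$ be a nonempty compact symmetric set such that $\cV$ is continuous on $E\times\R$. Let $\widetilde\cV$ be the continuous law that extends $\cV|_{E\times\R}$ by linear interpolation in the angle. Let $I\subset\Sp$ be open and symmetric, let $\delta>0$, and let $K$ have radius of curvature $\delta^{-1}\mathbf 1_{I\setminus E}$. Then
\[
v^K(x,t):=\min_{k\in K}v(x+k,t)
\]
satisfies item (3) of Definition \ref{def:solution}. At every local minimum of $v^K-\varphi$ with $\nabla\varphi\neq0$ and $n_\varphi\in I$,
\begin{equation}\label{eq:eroded}
V_\varphi\le\widetilde\cV(n_\varphi,H_\varphi)+\Lambda\delta .
\end{equation}
\end{lemma}

\begin{proof}
Let $\varphi$ touch $v^K$ from below at $(x_0,t_0)$, and let $k_0$ realize the minimum there. Then $\varphi(y-k,t)\le v(y,t)$ for $k\in K$ near $k_0$ and $(y,t)$ near $(x_0+k_0,t_0)$, with equality at these base points. In particular, $\varphi(\cdot-k_0,\cdot)$ is a test function for $v$. This gives item (3), the speed limit $V_\varphi\le\Lambda(H_\varphi)_+$, and \eqref{eq:eroded} for $n_\varphi\in E$.

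Let $n_\varphi\in I\setminus E$. The function $k\mapsto\varphi(x_0+k_0-k,t_0)$ has a local maximum on $K$ at $k_0$. So $k_0$ is the boundary point with inner normal $n_\varphi$, and near $k_0$ the curve $\partial K$ is a circular arc of curvature $\delta$. The second order condition along this arc is $H_\varphi\ge-\delta$. If $H_\varphi\le0$, then $V_\varphi\le0\le\widetilde\cV(n_\varphi,H_\varphi)+\Lambda\delta$.

If $H_\varphi>0$, the maximum along the arc is nondegenerate. Maximizing $\varphi(y-k,t)$ over a short arc around $k_0$ then defines a smooth test function for $v$. It has velocity $V_\varphi$ and curvature $(1/H_\varphi+1/\delta)^{-1}<\delta$. The speed limit gives $V_\varphi\le\Lambda\delta$, and \eqref{eq:eroded} follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:comparison} (Comparison and stability)}

\begin{proof}
\textit{Step 1 (Comparison).}
Fix $T,\delta>0$. By Lusin's theorem, there is a set $E$ as in Lemma \ref{lem:erosion}, for both $v$ and $-u$, with $\mathcal H^1(\Sp\setminus E)\le\delta^2$. Take $I=\Sp$ and center $K$ at the origin. Its diameter is at most $\delta$. For $t\le T$, define
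\[
\underline v(x,t):=\min_{|z|\le\Lambda\delta(T-t)}v^K(x+z,t)\le v(x,t).
\]
Let $\varphi$ touch $\underline v$ from below at $(x_0,t_0)$ with $t_0<T$, and let $z_0$ be a minimizer. Then $\varphi\big(y-\frac{T-t}{T-t_0}z_0,t\big)$ is a test function for $v^K$. If $\nabla\varphi\ne0$, then $z_0=-\Lambda\delta(T-t_0)n_\varphi$, and this test function has velocity $V_\varphi+\Lambda\delta$. By Lemma \ref{lem:erosion}, $\underline v$ is a viscosity supersolution of $V=\widetilde\cV(n,H)$ in the usual sense.

In the same way we obtain a viscosity subsolution $\overline u\ge u$ of the same equation. At $t=0$, the inequalities $\overline u\le u_0\le\underline v$ hold up to an error that tends to zero with $\delta$. The comparison principle for continuous geometric equations \cite{GGIS,Giga} gives $u\le\overline u\le\underline v+o(1)\le v+o(1)$ for $t<T$. This proves (i).

\textit{Step 2 (Stability).}
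Let $v$ be the lower half-relaxed limit of $u_j$. Items (1) and (3) say that $u_j$ is a viscosity supersolution of the continuous equation $V=\Lambda H_+$. They therefore pass to $v$, and comparison with shrinking discs gives $v(\cdot,0)\ge u_0$. By (i) and symmetry, it remains to verify item (2).

By the theorems of Lusin and Egorov, almost every $n$ is a density point of a compact symmetric set $E$ that avoids the exceptional sets of all $u_j$, and on which the $\cV_j$ are continuous and converge locally uniformly. Let $\varphi$ touch $v$ from below at $(x_0,t_0)$ with $n_\varphi=n$. Fix $\delta>0$, let $I$ consist of two short arcs around $\pm n$, and place $K$ so that its point with inner normal $n$ is the origin. Since $n$ is a density point, $k\cdot n\ge b|k|^2$ on $K$, where $b\to\infty$ as $I$ shrinks. Given $\kappa>0$, Taylor expansion then shows that
\[
\varphi-\kappa\big(|x-x_0|^2+|t-t_0|^2\big)
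\]
touches $v^K$ strictly from below at $(x_0,t_0)$ if $I$ is small enough. The function $v^K$ is the lower half-relaxed limit of $u_j^K$. We apply \eqref{eq:eroded} to $u_j^K$ at nearby minimum points, and let $j\to\infty$, then $\kappa\to0$, and then $\delta\to0$. This gives $V_\varphi\le\cV(n,H_\varphi)$.
\end{proof}

\appendix
\section{Existence of translating solutions}\label{sec:appendix}

Here $\eps$ is fixed, and \eqref{eq:graph} carries the modified Lagrangian, which is independent of $(x,y)$ for $|v|\ge v_0$.

\begin{theorem}\label{thm:translator}
For every $c>0$ there are $R\le C/(c\eps)$ and a smooth solution $U$ of \eqref{eq:graph} on $[0,R]\times\R$ such that $U_t>0$, $|U_x|\le v_0$, $U(x,t+1/c)=U(x,t)+1$, and \eqref{eq:order} holds.
\end{theorem}

\begin{proof}
\textit{Step 1 (A periodic solution for each length).}
Fix $R>0$ and impose $U_x(0,t)=-v_0$ and $U_x(R,t)=v_0$. The equation has the form $U_t=\mathsf F(x,U,U_x,U_{xx})$. Here $\mathsf F$ is smooth, periodic in $U$, and, for bounded slopes, uniformly parabolic and affine for large $|U_{xx}|$. Since $\mathsf F(x,U,\pm v_0,0)=0$, the bound $|U_x|\le v_0$ is preserved. The function $U_x$ solves a quasilinear Dirichlet problem with at most quadratic growth in its gradient. Solutions therefore exist for all time, with uniform bounds on all derivatives for $t\ge1$ \cite[Chapter VI]{LSU}. There is no stationary solution, because an extremal that starts with slope $-v_0$ keeps this slope.

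As initial datum we take a solution of the ordinary differential equation $\mathsf k=\text{const}>0$, with the constant chosen by shooting so that the boundary conditions hold. Its slope can cross $\pm v_0$ only upwards, so $|U_x|\le v_0$. The resulting solution is increasing in time. Translating it in time, and by integers in $U$, we obtain in the limit a solution for all $t\in\R$ with $U_t\ge0$.

The family of all such solutions is compact modulo integers. Each has $U_t>0$ by the strong maximum principle and Hopf's lemma, so $U_t$ has a uniform positive lower bound. Let $T$ be the least number with $U(\cdot,t+T)\ge U(\cdot,t)+1$ for all $t$. For a limit of time translates, equality holds at some point, and hence everywhere. This is a periodic solution with mean speed $c(R)=1/T$.

\textit{Step 2 (Choice of the length).}
By comparison, $c(R)$ does not depend on the solution. By compactness it is continuous in $R$. The parabola $v_0(x-R/2)^2/R+c_1t$ is a subsolution for any given $c_1$ once $R$ is small. Thus $c(R)\to\infty$ as $R\to0$. Integrating the first equation in \eqref{eq:burgers} and using Jensen's inequality gives
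\[
L_v(v_0)-L_v(-v_0)=\int_0^R\!\!\int_0^T\mathsf k\,U_t\de t\de x\ge C^{-1}\eps R\,c(R).
\]
Hence $c(R)=c$ for some $R\le C/(c\eps)$.

\textit{Step 3 (Ordering of translates).}
Let $R>1$, and define $b$ on $[0,R-1]\times\R$ by $U(x+1,t+b(x,t))=U(x,t)$. The function $b$ is smooth and periodic in time, and the inequality in \eqref{eq:order} is equivalent to $b_x\le0$. This holds at $x=0$ and at $x=R-1$ by the boundary conditions. We differentiate the defining identity and subtract the equations at the two points. By periodicity of $\mathsf F$ in $x$, this gives $b_t=a_1b_{xx}+a_2b_x$ with smooth coefficients and $a_1>0$. So $b_x$ solves the divergence form equation $\partial_tb_x=\partial_x(a_1\partial_xb_x+a_2b_x)$.

It follows that $b_x$ lies below the solution of this equation with zero boundary values and initial value $(b_x)_+$. By Hopf's lemma, the integral of that solution is strictly decreasing unless the solution vanishes. Since $b_x$ is periodic in time, we conclude that $(b_x)_+=0$.
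\end{proof}

\begin{thebibliography}{99}

\bibitem{AFP} L.~Ambrosio, N.~Fusco, and D.~Pallara, \emph{Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.

\bibitem{Angenent1} S.~Angenent, \emph{Parabolic equations for curves on surfaces. I}, Ann. of Math. 132 (1990), 451--483.

\bibitem{Angenent2} S.~Angenent, \emph{Parabolic equations for curves on surfaces. II}, Ann. of Math. 133 (1991), 171--215.

\bibitem{BM} C.~Baesens and R.~S.~MacKay, \emph{Gradient dynamics of tilted Frenkel--Kontorova models}, Nonlinearity 11 (1998), 949--964.

\bibitem{Bangert88} V.~Bangert, \emph{Mather sets for twist maps and geodesics on tori}, Dynamics Reported 1 (1988), 1--56.

\bibitem{Bangert94} V.~Bangert, \emph{Geodesic rays, Busemann functions and monotone twist maps}, Calc. Var. Partial Differential Equations 2 (1994), 49--63.

\bibitem{Bangert99} V.~Bangert, \emph{Minimal measures and minimizing closed normal one-currents}, Geom. Funct. Anal. 9 (1999), 413--427.

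\bibitem{BCN} G.~Barles, A.~Cesaroni, and M.~Novaga, \emph{Homogenization of fronts in highly heterogeneous media}, SIAM J. Math. Anal. 43 (2011), 212--227.

\bibitem{BG} G.~Barles and C.~Georgelin, \emph{A simple proof of convergence for an approximation scheme for computing motions by mean curvature}, SIAM J. Numer. Anal. 32 (1995), 484--500.

\bibitem{BS} G.~Barles and P.~E.~Souganidis, \emph{A new approach to front propagation problems: theory and applications}, Arch. Rational Mech. Anal. 141 (1998), 237--296.

\bibitem{Burago} D.~Burago, \emph{Periodic metrics}, Adv. Soviet Math. 9 (1992), 205--210.

\bibitem{CM} L.~A.~Caffarelli and R.~Monneau, \emph{Counter-example in three dimension and homogenization of geometric motions in two dimension}, Arch. Ration. Mech. Anal. 212 (2014), 503--574.

\bibitem{CGN} A.~Chambolle, M.~Goldman, and M.~Novaga, \emph{Plane-like minimizers and differentiability of the stable norm}, J. Geom. Anal. 24 (2014), 1447--1489.

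\bibitem{CGP} R.~Cristoferi, L.~Ganedi, and L.~Pignatelli, \emph{Sharp interface limit of the Allen--Cahn equation with small periodic heterogeneities}, arXiv:2612.26630.

\bibitem{Crouzeix} J.-P.~Crouzeix, \emph{Some differentiability properties of quasiconvex functions on $\R^n$}, in Optimization and Optimal Control, Lecture Notes in Control and Inform. Sci. 30, Springer, 1981, 9--20.

\bibitem{DPL} G.~De~Philippis and T.~Laux, \emph{Implicit time discretization for the mean curvature flow of mean convex sets}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 21 (2020), 911--930.

\bibitem{DY} N.~Dirr and N.~K.~Yip, \emph{Pinning and de-pinning phenomena in front propagation in heterogeneous media}, Interfaces Free Bound. 8 (2006), 79--109.

\bibitem{FM} W.~M.~Feldman and P.~S.~Morfe, \emph{The occurrence of surface tension gradient discontinuities and zero mobility for Allen--Cahn and curvature flows in periodic media}, arXiv:2108.00558.

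\bibitem{FI} J.~Fischer and J.~Ingmanns, \emph{Quantitative homogenization of forced geometric motions through random fields of obstacles}, arXiv:2603.12179.

\bibitem{GMS} L.~Ganedi, A.~Marveggio, and K.~Stinson, \emph{Convergence of a heterogeneous Allen--Cahn equation to weighted mean curvature flow}, arXiv preprint, December 2024.

\bibitem{Giga} Y.~Giga, \emph{Surface evolution equations. A level set approach}, Birkh\"auser, 2006.

\bibitem{GGIS} Y.~Giga, S.~Goto, H.~Ishii, and M.-H.~Sato, \emph{Comparison principle and convexity preserving properties for singular degenerate parabolic equations on unbounded domains}, Indiana Univ. Math. J. 40 (1991), 443--470.

\bibitem{GSS} M.~E.~Gurtin, H.~M.~Soner, and P.~E.~Souganidis, \emph{Anisotropic motion of an interface relaxed by the formation of infinitesimal wrinkles}, J. Differential Equations 119 (1995), 54--108.

\bibitem{Hedlund} G.~A.~Hedlund, \emph{Geodesics on a two-dimensional Riemannian manifold with periodic coefficients}, Ann. of Math. 33 (1932), 719--739.

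\bibitem{Herman} M.~R.~Herman, \emph{Sur les courbes invariantes par les diff\'eomorphismes de l'anneau, Vol.~2}, Ast\'erisque 144 (1986).

\bibitem{KS} S.~Klempnauer and J.~P.~Schr\"oder, \emph{The stable norm on the 2-torus at irrational directions}, arXiv:1512.02447.

\bibitem{Kotani} S.~Kotani, \emph{Ljapunov indices determine absolutely continuous spectra of stationary random one-dimensional Schr\"odinger operators}, in Stochastic Analysis (Katata/Kyoto, 1982), North-Holland, 1984, 225--247.

\bibitem{LSU} O.~A.~Lady\v zenskaja, V.~A.~Solonnikov, and N.~N.~Ural'ceva, \emph{Linear and quasilinear equations of parabolic type}, American Mathematical Society, 1968.

\bibitem{LS} P.-L.~Lions and P.~E.~Souganidis, \emph{Homogenization of degenerate second-order PDE in periodic and almost periodic environments and applications}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 22 (2005), 667--677.

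\bibitem{Mather} J.~N.~Mather, \emph{Differentiability of the minimal average action as a function of the rotation number}, Bol. Soc. Brasil. Mat. 21 (1990), 59--70.

\bibitem{Morfe} P.~S.~Morfe, \emph{A variational principle for pulsating standing waves and an Einstein relation in the sharp interface limit}, arXiv:2003.07298.

\bibitem{MorfeMobility} P.~S.~Morfe, \emph{Homogenization of the Allen--Cahn equation with periodic mobility}, arXiv:2011.15012.

\bibitem{MS} P.~S.~Morfe and P.~E.~Souganidis, \emph{Comparison principles for second order elliptic/parabolic equations with discontinuities in the gradient compatible with Finsler norms}, arXiv:2110.09377.

\bibitem{Moser} J.~Moser, \emph{A stability theorem for minimal foliations on a torus}, Ergodic Theory Dynam. Systems 8$^*$ (1988), 251--281.

\bibitem{Oaks} J.~A.~Oaks, \emph{Singularities and self-intersections of curves evolving on surfaces}, Indiana Univ. Math. J. 43 (1994), 959--981.

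\bibitem{Spohn} H.~Spohn, \emph{Interface motion in models with stochastic dynamics}, J. Statist. Phys. 71 (1993), 1081--1132.

\end{thebibliography}

\end{document}
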